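\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newcommand{\cO}{{\cal O}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\fil}{\operatorname{fil}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Clean ramification of characters on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every rank one sheaf on a smooth threefold becomes clean,
in the sense of Kato, after a modification of the boundary, provided
that the characteristic exceeds $50000$. The order and the conductor
of the sheaf are arbitrary.
\end{abstract}

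Let $U$ be a smooth variety over an algebraically closed field of
characteristic $p>0$. Given a covering of $U$ and a model $X\supset U$,
Saito \cite{S2} attaches ramification groups to the boundary points of
the Zariski--Riemann space, and points out that they depend on $X$.
A basic problem in the subject is to find one model on which the
ramification at every boundary point is governed by the ramification
at the generic points of the boundary. For a character $\chi$ of
$\pi_1(U)$, Kato \cite{K3} made this precise through the notion of
\emph{cleanliness}, and he showed that on a surface it is reached by
blowing up points. Abbes and Saito extended the notion to any rank and
formulated the expectation that it can always be reached by a proper
modification leaving $U$ unchanged \cite[\S1]{AS2}. To our knowledge
this has remained open in each dimension $\geqq3$, already for
characters of order $p$; see the introduction of \cite{Ya}.

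Our main result, Theorem \ref{main}, settles the case of characters on
threefolds for $p>50000$. The bound is absolute: it does not depend on
$U$, on the order of $\chi$ or on its conductor. Results that assume
cleanliness, such as the computation of the characteristic class in
\cite[3.7]{S1}, thereby apply to every rank one sheaf on a smooth
threefold in these characteristics. We do not reach small primes,
higher rank or dimension four, and we do not claim that the
modification is projective.

Resolution of singularities does not by itself give the theorem,
because blowing up a curve can destroy cleanliness. The character
defined by $T^p-T=(u+g(v))/t^p$ is clean along $t=0$. If $g'\neq0$, then
after blowing up $t=u=0$ it fails to be clean above every zero of $g'$.
The nearest known result in dimension three is Cossart's extension
\cite{Co} of Giraud's normal form \cite{Gi} for a function modulo
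$p$-th powers. There one works with a fixed form $df$. For a character,
the relevant form changes with the Witt vector representing it, and
the best Witt vector changes with the model.

The proof has three ingredients. The first is local. We attach to each
point an order $\nu$, such that $\chi$ is clean exactly when
$\nu\leqq1$, and show in Proposition \ref{small} that a point with
$\nu<p$ can be resolved. Local solutions are patched in Proposition
\ref{patch}, following Zariski \cite{Za}, and Proposition \ref{undo}
removes the modifications made inside $U$.

The second ingredient produces bounds independent of $\chi$. Albanese
\cite{Al} bounded the multiplicities of a projective model by
projecting from its worst points, and Abhyankar \cite{Ab} used this to
resolve threefolds for $p>5$. We apply the same idea to the Euler
number of $\chi$ on linear curve sections. In a linear system of degree
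$m$ this number grows like $m^3$, whereas the Swan conductors contribute
only $O(m^2)$. Together with the Deligne--Kato formula, this gives in
Proposition \ref{alb} a singular model at each point of which the
multiplicity, the discriminant and the drop of the Swan conductor are
all at most $85$.

The third ingredient is a local fibration in curves, in the spirit of
Jung's method and of \cite{BP}. The bounds make the fibration tame, and
intersection theory then controls $\nu$ along the fibers (Proposition
\ref{along}). Across the fibers, $\nu$ is controlled by following a
sequence of infinitely near points of the base (Proposition
\ref{across}). The estimate used there is a Newton polygon argument of
the kind found in \cite{Gi}, \cite{K3} and \cite{Mo}.

Resolution of singularities in all dimensions for large $p$, also based
on Jung's method, has been announced with a sketch of proof in
\cite{JS}. We use neither this nor the resolution of threefolds
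\cite{CP}.

\subsection*{Convention}
The field $k$ is algebraically closed of characteristic $p>0$. Varieties
are integral, separated and of finite type over $k$. Points are closed
unless they are called generic. An \emph{snc pair} $(Y,E)$ is a smooth
variety with a simple normal crossing divisor. A \emph{toric
modification} of a toroidal pair is one given by a subdivision of its
cones. Swan conductors and cleanliness depend only on the $p$-primary
part of a character, so we take $\chi\in H^1(U,\bZ/p^n\bZ)$.

\tableofcontents

\section{Preliminaries}

\subsection{Witt vectors and cleanliness}

For a Witt vector $a=(a_{n-1},\dots,a_0)$ put
$$\omega(a)=\sum_i a_i^{p^i-1}da_i .$$
The map $\omega$ is additive and $\omega\circ F=0$. For an effective
divisor $R$, the conditions $a_i^{p^i}\in\cO(R)$ define a subgroup
$\fil_R$, which $\omega$ maps into $\Omega^1(\log)(R)$. Over a complete
discrete valuation field we write $\fil_r$ for $r\geqq0$. The Swan
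conductor $\sw(\chi)$ is the least $r$ such that $\chi$ is represented
by an element of $\fil_r$.

\begin{pr}[{\cite{K2}, \cite[Proposition 10.7]{AS1}}]\label{BK}
Suppose that $a\in\fil_r$ represents $\chi$ and that $r\geqq1$. The
class of $\omega(a)$ modulo forms with logarithmic pole of order $<r$
depends only on $\chi$. It is non-zero if and only if $r=\sw(\chi)$.
\end{pr}

For $r=\sw(\chi)$, this class is the \emph{refined Swan conductor}, up to
a sign which we ignore.

\begin{df}[\cite{K3}]
Let $(Y,E)$ be an snc pair and $\chi$ a character of $Y\sm E$. The Swan
divisor is $R=\sum_D\sw_D(\chi)D$, where $D$ runs through the components
of $E$. We call $\chi$ \emph{clean} at $y$ if, for every $D\ni y$ with
$\sw_D(\chi)>0$, the refined Swan conductor, viewed as a section of
$\Omega^1_Y(\log E)(R)|_D$, does not vanish at $y$. If this holds at
every point, we call $(Y,E)$ a \emph{clean pair}.
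\end{df}

Let $P$ be a sharp, fine and saturated monoid and
$A=k[[P]][[u_1,\dots,u_m]]$. Let $A^\circ$ be obtained from $A$ by
inverting $P$. A monomial of $A^\circ$ has an exponent
$(q,j)\in P^{\rm gp}\times{\mathbf N}^m$, and is regular if $q\in P$.
The \emph{terms} of $a\in W_n(A^\circ)$ are $(0,0)$ and the elements
$p^i(q,j)$, where $(q,j)$ is the exponent of a monomial occurring in
$a_i$. We call $a$ \emph{reduced} if no $a_i$ contains a non-regular
monomial whose exponent is divisible by $p$. A \emph{weight} is a
primitive integral linear form $w$ on exponents which is non-negative on
$P\times{\mathbf N}^m$; it defines a discrete valuation. The terms on which
$w$ is minimal are called \emph{leading}. Keeping only the corresponding
monomials gives a Witt vector ${\rm in}_w(a)$.

\begin{lm}\label{red}
{\rm 1.} Every character of ${\rm Spec}\,A^\circ$ has a reduced
representative. At a point of an snc pair, with algebraic coordinates,
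such a representative exists Zariski locally.

{\rm 2.} If $b\neq0$ is a Witt vector none of whose non-zero components
is a $p$-th power, then $\omega(b)\neq0$.

{\rm 3.} Let $a$ be reduced and let $-r$ be the minimum of a weight $w$
on its terms. Then $\sw_w(\chi)=r$. If $r>0$, the refined Swan conductor
is $\omega({\rm in}_w(a))$.
\end{lm}

\begin{proof}
1. We use descending induction on $i$. Write $a_i=b^p+c$, where $b^p$
collects the monomials with exponent divisible by $p$. Modulo the image
of $F-1$ we may replace $a_i$ by $b+c$ without changing $a_j$ for $j>i$.
On repeating this, the pole orders of $b$ are divided by $p$ each time,
so $b$ eventually becomes regular. At a smooth point the coordinates
form a $p$-basis of the local ring, so the decomposition is Zariski
local.

2. If $i$ is the largest index with $b_i\neq0$, the $i$-th iterate of
the Cartier operator sends $\omega(b)$ to $db_i\neq0$.

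3. Apply 2 to ${\rm in}_w(a)$ and use Proposition \ref{BK}.
\end{proof}

Let $y$ be a point of an snc pair. Choose coordinates $t_i$ defining the
components of $E$ through $y$, and further coordinates $u_j$. Let $Z$ be
the stratum $\{t_i=0\text{ for all }i\}$ and $a$ a reduced
representative. By Lemma \ref{red}.3 we have $a\in\fil_R$. We write $t^R$
for the monomial equation of $R$, and define the \emph{order}
$$\nu(y)=\inf\{\,|j|\ :\ (-R,j)\text{ is a term of }a\,\}
\in{\mathbf N}\cup\{\infty\}.$$
If $R=0$ near $y$, then $\nu(y)=0$.

\begin{lm}\label{order}
{\rm 1.} The order $\nu(y)$ is independent of the choices, and $\chi$ is
clean at $y$ if and only if $\nu(y)\leqq1$.

{\rm 2.} Let $a'\in\fil_{R'}$ represent $\chi$, with $R'\neq0$ at $y$.
Suppose that $t^{R'}\omega(a')|_Z$ vanishes at $y$ to finite order $m$.
Then $R'=R$ near $y$ and $\nu(y)\leqq m+1$.

{\rm 3.} Cleanliness is an open condition. If $(Y,E)$ is a clean pair
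and $\chi$ extends across a union $G$ of components of $E$, then
$(Y,E-G)$ is a clean pair.
\end{lm}

\begin{proof}
Assume $R\neq0$ at $y$. By Proposition \ref{BK}, the section
$\omega_Z=t^R\omega(a)|_Z$ depends only on $\chi$, up to a unit. Give
$d\log t_i$ degree $0$ and give $u_j,du_j$ degree $1$. By Lemma
\ref{red}.2, the lowest degree occurring in $\omega_Z$ is $\nu(y)$.
Hence $\nu(y)$ is intrinsic, and $\omega_Z$ vanishes to order $\nu(y)$ or
$\nu(y)-1$. A term $(-R,j)$ with $|j|=1$ comes from $a_0$, and gives a
non-zero coefficient of some $du_j$ at $y$. This proves 1. In 2, the form
$t^{R'}\omega(a')$ is non-zero on every component through $y$, so
Proposition \ref{BK} applies. For 3, use a Zariski local reduced
representative; it is regular along $G$.
\end{proof}

\subsection{Blow-ups of clean pairs}

\begin{lm}\label{blow}
Let $(Y,E)$ be a clean pair.

{\rm 1.} A smooth toric modification of $Y$, and the blow-up of $Y$ at a
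point of $E$, are clean pairs.

{\rm 2.} Suppose $\dim Y=3$ and let $\Gamma\subset E$ be an integral
curve. After finitely many blow-ups at points of $\Gamma$ and of its
strict transforms, $\Gamma$ is smooth and the blow-up along $\Gamma$ is
a clean pair.
\end{lm}

\begin{proof}
A toric modification preserves $\Omega^1(\log E)$, so Lemma \ref{order}.2
applies. Next, let $\pi$ be the blow-up of an ideal $I$ generated by
some of the coordinates at $y$, including at least one $t_i$. A
logarithmic vector field preserving $I$ lifts to a logarithmic vector
field. Hence $\chi$ is clean above $y$ in each of the following cases.

($\alpha$) $\nu(y)=0$. If $R\neq0$, some
$\omega(a)(t_i\partial/\partial t_i)$ generates $\cO(\pi^*R)$.

($\beta$) All terms of $a$ lie in $I\cO(R)$, and $u/t^R$ is a term for a
coordinate $u\in I$ other than the $t_i$. Let $R'$ be $\pi^*R$ minus the
exceptional divisor. Then $R'$ is effective because $1\in I\cO(R)$, we
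have $a\in\fil_{R'}$, and the functions $\omega(a)(g\,\partial/\partial u)$
for $g\in I$ generate $\cO(R')$.

For the maximal ideal, one of the two cases always occurs. This proves 1.

For 2, we may assume that $\Gamma$ is smooth, has normal crossings with
$E$ and is not a stratum. The set of points of $\Gamma$ above which the
blow-up is not clean is closed. It therefore suffices to remove any
given point $y$ from this set by finitely many blow-ups. After one
blow-up, we have $E=\{t\tau=0\}$ and $\Gamma=\{t=u=0\}$. Each further
blow-up is the substitution $(t,u)\mapsto(\tau t,\tau u)$, which keeps
$a$ reduced. Let $r$ be the Swan conductor along $t=0$. If no term has
$t$-exponent $-r$ and $u$-degree $0$, we are in case ($\beta$). If there
is such a term, its $\tau$-exponent eventually becomes smaller than that
of every term with $t$-exponent $-r$ and $u$-degree $1$. Then
$\nu\neq1$, and we are in case ($\alpha$).
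\end{proof}

We call the operations in Lemma \ref{blow} \emph{permissible blow-ups}.

\begin{lm}\label{near}
Let $(Y,E)$ be a clean pair of dimension $3$ and $G$ a union of
components of $E$. Let $\fa$ be an ideal, defined near $G$, which
vanishes identically on no component of $G$. After permissible blow-ups
with centers over $G\cap V(\fa)$, the ideal $\fa$ is invertible near the
strict transform of $G$.
\end{lm}

\begin{proof}
We treat the components one at a time, so assume that $G=\{g=0\}$ is
irreducible. Blow up points to make $\fa\cO_G$ invertible. By Lemma
\ref{blow}.2, we may further assume that each curve in its support is a
stratum $G\cap E_j$. Let $\alpha_j$ be the multiplicity of this curve, so
that locally $\fa+(g)=(t^\alpha,g)$. Blow up $G\cap E_j$ and its
successors in the strict transform of $G$, in all $\alpha_j$ times. Near
that strict transform $\{g'=0\}$ we then have $g=t^\alpha g'$, whence
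$\fa=(t^\alpha)$.
\end{proof}

\section{Clean modifications}

\subsection{Patching}

Let $X$ be a normal threefold, $U\subset X$ a smooth dense open subset
and $\chi$ a character of $U$.

\begin{df}
A \emph{modification} of $(X,U)$ is a proper morphism $Y\to X$ from a
normal variety which is an isomorphism over $U$. It is \emph{clean} if
$(Y,Y\sm U)$ is a clean pair. A point of $X$ is \emph{solvable} if it has
an open neighborhood $V$ such that $(V,V\cap U)$ has a clean
modification.
\end{df}

\begin{lm}\label{match}
Two clean modifications $Y_1,Y_2$ of $(X,U)$ become isomorphic over the
complement of a finite subset of $X\sm U$, after permissible blow-ups of
each.
\end{lm}

\begin{proof}
They agree outside finitely many curves and points of $X\sm U$. Let $\xi$
be the generic point of one of these curves. The regular surfaces
$Y_i\times_X{\rm Spec}\,\cO_{X,\xi}$ can be made equal by blowing up
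closed points on each. Such a point is the generic point of a curve in
$Y_i\sm U$. Lemma \ref{blow}.2 realizes its blow-up without changing
$Y_i$ over the generic point of any other curve of $X$.
\end{proof}

\begin{pr}\label{patch}
{\rm 1.} If every point of $X$ is solvable, then $(X,U)$ has a clean
modification.

{\rm 2.} Let $Y\to X$ be a modification. If every point of $Y$ above $x$
is solvable, then $x$ is solvable.
\end{pr}

\begin{proof}
1. By induction, suppose that $X=V_1\cup V_2$ and that $Y_i\to V_i$ are
clean modifications. Apply Lemma \ref{match} over $V_1\cap V_2$. The
blow-ups extend to the whole of $Y_i$, by Lemma \ref{blow}.2 applied to
the closures of the curves. The results agree over $V_1\cap V_2$ minus a
finite set $\Sigma$, and we glue $Y_1$ to $Y_2|_{V_2\sm\Sigma}$.

2. By properness, every point above some neighborhood of $x$ is solvable.
Apply 1.
\end{proof}

\begin{pr}\label{undo}
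Let $U'\subset U$ be a dense open subset. If $(X,U')$ has a clean
modification, then so has $(X,U)$.
\end{pr}

\begin{proof}
Let $f\colon Y\to X$ be a clean modification of $(X,U')$, put
$E=Y\sm U'$, and let $G$ be the union of the components of $E$ meeting
$f^{-1}(U)$. By Proposition \ref{patch}.1 we may shrink $X$ around a
point $x\notin U$, and so discard finitely many points of $U$. Thus we
assume that $X$ is affine, and that the locus in $U$ over which $f$ is
not an isomorphism is a smooth curve, possibly empty, with closure $C$.
We also assume that the ideal of $C$ is invertible on $f^{-1}(U)$. This
holds over the generic points of $C$, by the factorization of birational
morphisms of regular surfaces. We have $f^{-1}(C\cap U)\subset G$.

Blow up repeatedly the points outside $U$ on the strict transforms of
$C$. First $C$ becomes smooth. Then, by N\'eron's smoothening
\cite[\S3.3]{BLR}, the threefold becomes smooth along $C$, with
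coordinates $(\tau,u,v)$ such that $C=\{u=v=0\}$ and the boundary is
$\{\tau=0\}$. Further blow-ups make every monomial of $a$ involving $u$
or $v$ regular, so that $\chi$ is clean there. We obtain the blow-up
$X_1$ of an ideal $\fa$ with $V(\fa)=X\sm U$, such that $X_1$ is a clean
pair near the strict transform of $C$. Let $J\subset\cO_{X_1}$ be the
ideal of this strict transform.

Apply Lemma \ref{near} to $\fa\cO_Y$. Then $Y\dashrightarrow X_1$ is
defined near $G$, and we apply the lemma again to $J\cO_Y$ divided by its
divisorial part along $G$. All centers lie outside $f^{-1}(U)$. Now $\fa$
and $J$ are invertible on an open subset $Y^\circ\supset G\cup f^{-1}(U)$,
with divisors supported on $E$. In particular $f^{-1}(X\sm U)$ is a union
of components of $E$. By Lemma \ref{order}.3, $Y\sm f^{-1}(C)$ is a clean
modification of $(X\sm C,U\sm C)$.

On the closure of the graph of $Y\dashrightarrow X_1$, we have
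$V(J)\subset G\cup V(\fa)$. Choose $N$ such that $\fa^N\subset J$ there
outside $G$. Let $V\supset U$ be the open subset of the blow-up of
$J+\fa^{N+1}$ on $X_1$ where this ideal is generated by $\fa^{N+1}$. It is
an open subset of an iterated blow-up of clean points, so $(V,V\sm U)$ is
a clean pair. The strict transform $C_V\subset V$ of $C$ is proper over
$X$.

Blow up strata of $Y$ outside $f^{-1}(U)$, so that $J+\fa^{N+1}$ becomes
invertible on the inverse image of $Y^\circ$. Let $Y_V$ be the inverse
image of $V$ in it. A valuation with center in $V\sm U$ does not satisfy
$\fa^N\subset J$, so before these last blow-ups its center was on $G$.
Hence $Y_V\to V$ is proper.

Apply Lemma \ref{match} to $V$ and $Y_V$ over $V\sm C_V$, and extend the
blow-ups to $V$ and to $(Y,E)$. We get $V'\to V$ and $Y'\to Y$ which agree
over $V\sm\Sigma$, where $\Sigma$ is the union of $C_V$ and a finite
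subset of $V\sm U$. The inverse image of $\Sigma$ in $Y'$ is closed,
being proper over $X$. Glue its complement to $V'$. The result is
separated and proper over $X$ by the valuative criterion, and it is a
clean modification of $(X,U)$.
\end{proof}

\subsection{Points of small order}

\begin{pr}\label{small}
Let $(Y,E)$ be an snc pair of dimension $3$ and $\chi$ a character of
$Y\sm E$. A point $y$ with $\nu(y)<p$ is solvable.
\end{pr}

\begin{proof}
We use induction on $\nu=\nu(y)$ and may assume $\nu\geqq2$. Let $a$ be a
Zariski local reduced representative. The terms $(-R,j)$ with $|j|<p$
come from $a_0$. After a linear change of the $u_j$ we have coordinates
$(y_1,y_2,z)$ such that $E\subset\{y_1y_2=0\}$ and $t^Ra_0$ has order
$\nu$ on the $z$-axis. The function $h=t^R\omega(a)(\partial_z)$ has order
$\nu-1$ on this axis, since the $a_i$ with $i\geqq1$ contribute only in
order $\geqq p-1$. Hence $\Sigma=\{\partial_z^{\nu-2}h=0\}$ is a smooth
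surface, \'etale at $y$ over the $(y_1,y_2)$-plane. In the completion,
translate $z$ by a series in $y_1,y_2$ so that $\Sigma=\{z=0\}$.

Put $a'=a-a|_{z=0}\in\fil_R$. Its components are divisible by $z$, and
$\omega(a')(\partial_z)=t^{-R}h$. Comparing coefficients modulo $z^{p-1}$
gives
$$a'_0=t^{-R}\Bigl(\sum_{j=1}^{\nu-2}g_jz^j+\varepsilon z^\nu\Bigr),
\qquad g_j\in k[[y_1,y_2]],\quad \varepsilon\text{ a unit}.$$
By Kato's theorem for surfaces \cite[Theorem 4.1]{K3} and Lemma
\ref{blow}.1, there is a sequence of point blow-ups $S\to\bA^2$ above the
origin after which $\chi|_\Sigma$ is clean and all the ideals $(g_j,t^R)$
are invertible. The map $Y\times_{\bA^2}S\to Y$ is a modification. By
Proposition \ref{patch}.2 it suffices to treat a point $y'=(s,0)$ above
$y$.

At $y'$, each $g_j$ is either divisible by $t^R$ or a boundary monomial
times a unit. In the first case $t^{-R}g_jz^j$ lies in the maximal ideal
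and can be dropped. Thus $\chi$ is represented over the completion by
$a''+a'$. Here $a''\in\fil_{R_0}$ is a reduced representative of
$\chi|_\Sigma$ at $s$, with Swan divisor $R_0$, and
$$a'_0=\sum_{j\in I}\varepsilon_jm_jz^j,\qquad
\nu\in I\subset\{1,\dots,\nu\},\quad |I|\leqq\nu-1 .$$
The $\varepsilon_j$ are units and the $m_j$ are Laurent monomials in the
boundary coordinates, with $m_\nu=t^{-R}$.

Let $H$ be the inverse image of $\Sigma$. Take a smooth toric modification
$Y''$ near $y'$, for the union of the boundary and $H$, on which the
monomials $1$, $t^{-R_0}$ and $m_jz^j$ are locally totally ordered by
divisibility. It is an isomorphism outside the boundary. Let $E''$ be the
inverse image of the boundary and $H''$ the strict transform of $H$. At a
point $y''$ above $y'$, let $M=t^{-R''}$ be one of these monomials that
divides all the others. Then $R''$ is effective and supported on $E''$.
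For $i\geqq1$, the element $(a'_i)^{p^i}$ is a multiple of $z^pt^{-R}$,
hence of $zM$. So $a''+a'\in\fil_{R''}$, and the components $a'_i$ with
$i\geqq1$ contribute nothing to $\omega/M$ on the fiber over $y'$.

If $R''=0$, then $y''$ is clean. Assume $R''\neq0$, and let $I''$ be the
set of $j\in I$ such that $m_jz^j/M$ is a unit at $y''$. If $I''$ is
empty, then $\omega(a''+a')/M$ and $\omega(a'')/M$ have the same value at
$y''$ in $\Omega^1(\log(E''+H''))$. This value is non-zero, so $y''$ is
clean.

If $I''$ is not empty, then $y''\notin H''$. Let $\lambda\in{\mathbf G}_m$
act on the fiber over $y'$ by scaling $z$. The orbit of $y''$ lies in the
stratum of $y''$. On this orbit, $\omega(a''+a')(z\partial_z)/M$ is a power
of $\lambda$ times $\sum_{j\in I''}c_j\lambda^j$, with all $c_j\neq0$. The
exponents are distinct modulo $p$. By Vandermonde's determinant, the sum
vanishes at $\lambda=1$ to order at most $|I''|-1\leqq\nu-2$. Lemma
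\ref{order}.2 gives $\nu(y'')\leqq\nu-1$. We conclude by induction and
Proposition \ref{patch}.2.
\end{proof}

\section{Projections and fibrations}

From now on we assume $p>50000$.

\subsection{A model with bounded local invariants}

We view a character $\psi$ as a sheaf of rank one over a finite field of
characteristic different from $p$.

\begin{thm}[{\cite[Theorem 6.7]{K1}; see also \cite{Hu}}]\label{DK}
Let ${\cal C}$ be a normal flat curve over an excellent strictly henselian
trait with algebraically closed residue field. Assume that the generic
fiber is smooth and the closed fiber is reduced. Let $\psi$ be a character
of an open subset $j\colon{\cal U}\to{\cal C}$ containing the generic
points of the closed fiber. For a point $\zeta$ of the closed fiber, with
delta invariant $\delta_\zeta$, put
$$\iota_\zeta(\psi)=2\delta_\zeta+\sum_c(1+\sw_c\psi)
-\sum_\gamma(1+\sw_\gamma\psi).$$
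Here $c$ runs through the points of the geometric generic fiber outside
${\cal U}$ that specialize to $\zeta$, and $\gamma$ through the branches of
the closed fiber at $\zeta$. Then
$\iota_\zeta(\psi)=\dim R^1\Psi(j_!\psi)_\zeta-\dim R^0\Psi(j_!\psi)_\zeta$.
\end{thm}

In particular $\iota_\zeta(\psi)\geqq-1$, and $\iota_\zeta(\psi)\geqq0$ if
some $c$ specializes to $\zeta$.

\begin{pr}\label{alb}
Let $X_0$ be a normal projective threefold, $U\subset X_0$ a smooth open
subset which is the complement of an ample divisor, and $\chi$ a character
of $U$. There exist a normal projective threefold $X$ and a dense open
subset $U_1\subset X$, identified with an open subset of $U$, with the
following property. The complement $X\sm U_1$ is a union of prime divisors
$B$, and for each $x\in X\sm U_1$ there is a finite separable morphism
$\rho\colon X\to\bP^3$, sending $x$ to the origin of
$\bA^3={\rm Spec}\,k[u_1,u_2,z]$, such that {\rm (i)} and {\rm (ii)} hold.

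{\rm (i)} Let $Q$ be the reduced equation of the union $\Delta$ of
$\rho(X\sm U_1)$ and the branch locus. Let $b$ be the order of $Q(0,0,z)$
at $0$ and $\mu$ the local degree of $\rho$ at $x$. Then $\mu+b\leqq85$.

{\rm (ii)} Let $C$ be the inverse image of the $z$-axis and $n_B$ the
degree of the germ $(B,x)$ over the germ $(\bA^2,0)$. Then
$$\sum_Bn_B\sw_B(\chi)-\sum_\gamma\sw_\gamma(\chi|_C)\leqq85,$$
where $\gamma$ runs through the branches of $C$ at $x$.
\end{pr}

\begin{proof}
Let $H$ be very ample and put $V_m=H^0(X_0,mH)$. Call a subspace
$W\subset V_m$ \emph{large} if $\dim W>\frac12\dim V_{m+1}$. Then
$\ell W\cap\ell'W\neq0$ for all non-zero $\ell,\ell'\in V_1$, so $W$ defines
a birational map. Let $X_W$ be the normalization of its image and $d(W)$
the degree of the image. Let $U_W\subset X_W$ be the complement of those
prime divisors whose valuation is not that of a prime divisor of $U$. As
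$U$ is affine, there is a birational morphism $U_W\to U$. It contracts no
divisor and $U$ is smooth, so it is an open immersion.

Two general members of $W$ cut out a generically reduced irreducible curve
on $X_W$. Let $g$ be the genus of its normalization. Call the points of the
normalization lying outside $U_W$ \emph{punctures}, and put
$$e(W,\psi)=2g-2+\sum_{\text{punctures }c}(1+\sw_c\psi),\qquad
\Phi(W)=3d(W)+e(W,1)+e(W,\chi).$$
Up to sign, $e(W,\psi)$ is an Euler number, so it is the same for all
general curves and for the geometric generic one. We have $\Phi(W)\geqq-1$.

For $W=V_m$ we have $d(W)=m^3H^3$ and $2g-2=2m^3H^3+O(m^2)$. The sum over
the punctures is $O(m^2)$, because it is bounded in terms of the boundary
and the poles of one Witt vector on $U$. Thus
$\Phi(V_m)=(42+o(1))\dim V_m$. Choose a large $W$ minimizing
$\Phi(W)+85\,{\rm codim}\,W$. Then
${\rm codim}\,W\leqq(\frac{42}{85}+o(1))\dim V_m$. For $m\gg0$, every
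hyperplane $W'\subset W$ is therefore large, and
\begin{equation}\label{min}
\Phi(W)-\Phi(W')\leqq85 .
\end{equation}
We take $X=X_W$ and $U_1=U_W$.

Given $x$, let $W'$ be the hyperplane of sections vanishing at $x$, and
let $\Sigma\ni x$ be its finite base locus on $X$. Choose general
$s_0\in W$ and $s_1,s_2,s_3\in W'$, and define $\rho$ by
$(u_1,u_2,z)=(s_1,s_2,s_3)/s_0$. Above the origin lie $\Sigma$ and $d(W')$
further points. These further points are in $U_1$, and $\rho$ is \'etale at
them. Writing $\mu_{x'}$ for local degrees, we get
$d(W)-d(W')=\sum_{x'\in\Sigma}\mu_{x'}$.

The curve $C$ is birational to a general curve for $W'$. Consider the
family $s_1=s_2-\tau s_0=0$ near $\tau=0$. Its generic member is a general
curve for $W$, and is the inverse image of a general line $L$ of $\bP^3$.
After a finite base change and normalization, we obtain a proper curve
${\cal C}$ as in Theorem \ref{DK}, whose closed fiber is finite and
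birational over $C$. For $x'\in\Sigma$, let $\iota_{x'}(\psi)$ be the sum of
the $\iota_\zeta(\psi)$ over the points $\zeta$ above $x'$. There are at
most $\mu_{x'}$ such points, so $\iota_{x'}(\psi)+\mu_{x'}\geqq0$.

Outside $\Sigma$, the curve $C$ meets $X\sm U_1$ only at smooth points of
$X$. There the boundary is a Cartier divisor, so some puncture specializes
to each $\zeta$ above such a point, and $\iota_\zeta(\psi)\geqq0$. Every
puncture for $W'$ is a branch of $C$ at a point of $\Sigma$ or of
$X\sm U_1$. The genus of the generic fiber of ${\cal C}$ exceeds that of the
normalization of $C$ by $\sum_\zeta\delta_\zeta$. It follows that
$e(W,\psi)-e(W',\psi)\geqq\sum_{x'\in\Sigma}\iota_{x'}(\psi)$. Hence
(\ref{min}) yields
\begin{equation}\label{three}
\sum_{x'\in\Sigma}\Bigl(\mu_{x'}+\bigl(\iota_{x'}(1)+\mu_{x'}\bigr)
+\bigl(\iota_{x'}(\chi)+\mu_{x'}\bigr)\Bigr)\leqq85,
\end{equation}
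and all three summands are non-negative.

In particular, all local degrees above the origin are less than $p$. So
$\rho$ is generically \'etale along $C$, the $z$-axis is not contained in
$\Delta$, and $\rho$ is tame along the components of $\Delta$ through the
origin. The general line $L$ meets $\Delta$ transversally, in $b$ points
specializing to the origin. At a point $c$ above one of them, $\rho$ has the
\'etale local form $(v,w_1,w_2)\mapsto(v^{e_c},w_1,w_2)$ with $e_c<p$.

Let $\beta_{x'}$ be the number of branches of $C$ at $x'$, and $\delta_{x'}$
the sum of the $\delta_\zeta$ above $x'$. Computing the discriminant of $z$
on both fibers of ${\cal C}$ gives
$$\sum_{c\to x'}(e_c-1)=2\delta_{x'}+\mu_{x'}-\beta_{x'} .$$
Adding the number of punctures specializing to $x'$, we find
\begin{equation}\label{ram}
\#\{\text{punctures }c\to x'\}+\sum_{c\to x'}(e_c-1)=\iota_{x'}(1)+\mu_{x'} .
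\end{equation}
Each of the $b$ points is the image of a puncture or of a ramified point.
So (\ref{three}) and (\ref{ram}) imply (i).

For (ii), we claim that a puncture $c\in B$ specializing to $x$ satisfies
\begin{equation}\label{gap}
\sw_c(\chi)\geqq r-2e,\qquad\text{where } r=\sw_B(\chi),\ e=e_c .
\end{equation}
We may assume $r>0$. The point $c$ is general on $B$, and the curve is given
near it by $w_i=\alpha_i+\lambda_iv^e+O(v^{2e})$ with general $\lambda_i$.
Represent $\chi$ by $a\in\fil_{rB}$ and write
$v^r\omega(a)=f_0\,d\log v+f_1dw_1+f_2dw_2$. If $f_0(c)\neq0$, the
restriction of $\omega(a)$ to the curve has logarithmic pole order $r$.
Otherwise $v$ divides $f_0$, and $(f_1,f_2)(c)\neq0$. The coefficient of
$v^ed\log v$ in the restriction of $v^r\omega(a)$ is then
$e\sum_if_i(c)\lambda_i$ plus a quantity independent of $\lambda$, so it is
non-zero. In both cases the pole order is at least $r-e$. On the other hand,
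on the curve we have $a=a'+(F-1)a''$ with $a'\in\fil_{\sw_c(\chi)}$ and
$a''\in\fil_{[r/p]}$. So $r-e\leqq\max(\sw_c(\chi),r/p)$, and (\ref{gap})
follows.

Exactly $n_B$ punctures on $B$ specialize to $x$. By (\ref{gap}) and
(\ref{ram}), the left side of (ii) is at most
$$\iota_x(\chi)-\iota_x(1)+2\bigl(\iota_x(1)+\mu_x\bigr)
=\bigl(\iota_x(\chi)+\mu_x\bigr)+\bigl(\iota_x(1)+\mu_x\bigr)\leqq85 .
\qedhere$$
\end{proof}

\subsection{A toroidal fibration}\label{ssfib}

Fix $X,U_1,x$ and $\rho$ as in Proposition \ref{alb}. We shrink $X$ around
$x$ whenever necessary. Put $Q_i=\partial_z^iQ$ and $\Pi=\prod_{i<b}Q_i$.
As a polynomial in $z$ over $k[[u_1,u_2]]$, each $Q_i$ has $b-i$ roots
specializing to $0$, counted with multiplicity. We call these roots
\emph{small}. They are separable because $b<p$. The number $N$ of distinct
small roots of $\Pi$ is at most $b(b+1)/2$.

By blowing up points above $0\in\bA^2$, we find an snc pair $(S,E_S)$ over a
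neighborhood of $0$, with $E_S$ containing the fiber over $0$, which
satisfies the following conditions.

(a) The roots of $\Pi$ define sections of $\bP^1$ over the normalization of
$S$ in a splitting field. These sections are disjoint outside $E_S$, and the
small roots are \'etale over the complement of $E_S$.

(b) At each point of $X$ not lying over $E_S$, the pair $(X,X\sm U_1)$ is a
clean pair.

\noindent
Condition (b) can be met because the bad locus in $X$ has dimension at most
$1$. Both conditions persist when points of $E_S$ above $0$ are blown up.

Take the product of the ideals of the pairwise intersections of the sections
in (a), and let $Y_0$ be the normalized blow-up of $S\times\bP^1$ along its
norm. Let $Y=Y(S)$ be the normalization of $Y_0$ in the function field of
$X$, restricted to the part above our neighborhood of $x$. Let
$U'\subset U_1$ be the complement of $\{\Pi=0\}$ and of the inverse image of
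$E_S$. Then $Y\to X$ is a modification of $(X,U')$. We call $Y\sm U'$ the
boundary of $Y$. A point of $E_S$ is \emph{free} if it lies on only one
component of $E_S$, and is a \emph{crossing} otherwise.

\begin{lm}\label{tor}
Let $y\in Y$ be a point above $x$, with image $s\in S$.

{\rm 1.} The completion of $\cO_{Y,y}$ is obtained from some $k[[P]]$ by
adjoining formal variables, and the monomials of $P$ define the boundary.
The boundary coordinates at $s$ are monomials of $P$, and the quotient of
$P^{\rm gp}$ by the subgroup they generate has no $p$-torsion. If $s$ is
free, with coordinates $(t,u)$ and $E_S=\{t=0\}$, then $u$ is one of the
formal variables. Apart from $u$ there is at most one formal variable.

{\rm 2.} Suppose that $s$ is free. The sheaf $K=\Omega^1_{Y/S}(\log)$ has
non-negative degree on each component of the fiber over $s$ that is
contracted to $x$. The sum of these degrees, weighted by the multiplicities
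in the fiber, is $\mu(N-1)$.
\end{lm}

\begin{proof}
Since $b<p$, the small roots generate a Galois extension of degree prime to
$p$ of the completion of $\cO_{S,s}$, and it is \'etale outside $E_S$. By
Abhyankar's lemma they lie in a Kummer extension, with group $\Gamma$ of
order prime to $p$. The differences of distinct small roots are monomials
times units. Moreover, $\alpha-\beta$ and $\alpha-\beta'$ are comparable for
divisibility, since their difference is of the same form.

Hence, near $z=0$, the normalized base change $\tilde Y$ of $Y_0$ is the
semi-stable curve obtained by blowing up the ideals $(z-\alpha,\alpha-\beta)$.
The small roots define disjoint sections in its smooth locus. Its closed
fiber consists of the strict transform of the $z$-axis and a tree of lines
with coordinates $(z-\alpha)/(\alpha-\beta)$. Each line has at least three
special points, and the degrees of the logarithmic dualizing sheaf on the
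lines add up to $N-1$.

We examine the stabilizer in $\Gamma$ of a point of $\tilde Y$. At a node or
at a point of a section, it preserves each branch and acts diagonally on
monomial coordinates. The quotient then has the form stated in 1.

Consider any other point of a line $\ell$. Let $i$ be maximal such that some
root of $Q_i$ has a finite reduction in the coordinate of $\ell$. After
division by a monomial, $Q_i$ reduces to a polynomial in this coordinate. Its
degree is the number of such roots, and is less than $p$. If the degree were
at least $2$, the derivative would have a root, contradicting the maximality
of $i$. So there is exactly one such root, and it is fixed by the stabilizer
of $\ell$. Its reduction is a special point. The stabilizer of our point thus
fixes three points of $\ell$, counting infinity, and acts trivially on
$\ell$. It therefore has an invariant formal coordinate along the fiber, and
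the quotient again has the form stated in 1.

Finally, above the henselization at $x$, the morphism $Y\to Y_0$ is finite of
degree $\mu<p$ and \'etale outside the boundary. It is therefore Kummer
\'etale \cite[Theorem 7.6]{Il}. This gives 1 and, by the projection formula,
2.
\end{proof}

\begin{pr}\label{along}
Let ${\cal Y}$ be a smooth toric modification of $Y$ with snc boundary, and
let $s\in S$ be a free point above $0$, with coordinates $(t,u)$. Let $D$ be a
boundary component above $E_S$ with $\sw_D(\chi)>0$, and let $Z$ be a
component of $D\cap\{u=0\}$ contracted to $x$. Divide the refined Swan
conductor on $D$ by the largest possible power of $u$ along $Z$. Then its
restriction to $Z$ vanishes at any point to order at most $46369$.
\end{pr}

\begin{proof}
Let $R$ be the Swan divisor on ${\cal Y}$, and keep the notation $K$ for the
pull-back of $K$. By Lemma \ref{tor}.1, ${\cal Y}$ is formally a product with
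the $u$-line. Over the henselization at $x$, the divisor of $t$ on the smooth
surface $\{u=0\}$ is $\sum m_ZZ+\tilde C$. Here the $Z$ are the smooth proper
curves contracted to $x$, and $\tilde C$ is the normalization of the germ of
$C$.

For $Z$ as in the statement, we have a non-zero section of
$\Omega^1_{\cal Y}(\log)(R)|_Z$. The bundle $\Omega^1_{\cal Y}(\log)|_Z$ is an
extension of $K|_Z$ by a trivial bundle, and $K\cdot Z\geqq0$. So the order of
any zero of the section is at most $(R+K)\cdot Z$. In particular
$(R+K)\cdot Z\geqq0$. This inequality also holds when $Z$ lies on a component
with Swan conductor $0$, because then $R\cdot Z\geqq0$.

The character is unramified along the boundary component containing
$\tilde C$. Restricting local representatives in $\fil_R$ to $\tilde C$ shows
that $R\cdot\tilde C\geqq\sum_\gamma\sw_\gamma(\chi|_C)$. The part of $R$
supported on the proper curves $Z$ has intersection number $0$ with
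${\rm div}(t)$. The remaining part has intersection number
$\sum_Bn_B\sw_B(\chi)$. By Proposition \ref{alb} and Lemma \ref{tor}.2,
$$\sum_Zm_Z(R+K)\cdot Z\leqq85+\mu(N-1)
\leqq85+\tfrac12(85-b)b(b+1)\leqq46369 .\qedhere$$
\end{proof}

\subsection{The order across the fibers}

Let $y\in Y$ be a point above $x$, with image $s$ and monoid $P$. Call a weight
\emph{interior} if it is positive on $P\sm\{0\}$ and zero on the formal
variables. An interior weight $w$ defines a boundary component $D_w$ of a toric
modification of $Y$. Its restriction to $S$ defines a boundary curve $E_w$ of a
toric modification of $S$. By Lemma \ref{tor}.1, the morphism of open strata
$D_w^\circ\to E_w^\circ$ is smooth.

Suppose that $\sw_w(\chi)>0$ and let $y'\in D_w^\circ$ lie above $y$. Let
$\sigma(w,y')$ be the order of vanishing of the refined Swan conductor along the
fiber of $D_w^\circ\to E_w^\circ$ through $y'$, where forms are allowed a
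logarithmic pole along this fiber. Let $\sigma(y)$ be the supremum of all the
$\sigma(w,y')$, or $0$ if there are none.

\begin{lm}\label{sig}
If $\sigma(y)\leqq2$, then $y$ is solvable for $(Y,U')$.
\end{lm}

\begin{proof}
Pass to a smooth toric modification with snc boundary. At a point above $y$,
take a reduced representative $a$, and pass locally to a further smooth toric
modification on which the fractional ideal generated by the boundary monomials
of the terms of $a$ is invertible. By Propositions \ref{patch}.2 and
\ref{small}, it suffices to prove $\nu(y'')<p$ at every point $y''$ above $y$ so
obtained.

Let $t^{-R''}$ generate this ideal at $y''$; we may assume $R''\neq0$. Take a
weight $w$ interior to the cone of $y''$, and a point $y'\in D_w^\circ$ above
$y''$. By Lemma \ref{red}.3, the form $t^{R''}\omega(a)$ is non-zero on the
stratum of $y''$, and it pulls back to the refined Swan conductor on
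$D_w^\circ$. The latter vanishes to order at most $2$ along the fiber through
$y'$. Apply Proposition \ref{along}, with $S$ replaced by a toric modification
containing $E_w$. It shows that the order of vanishing at $y'$ is at most
$2+46369$. The same bound holds at $y''$, so $\nu(y'')\leqq46372<p$ by Lemma
\ref{order}.2.
\end{proof}

We compute $\sigma$ with a reduced representative $a$ at $y$. The exponents span
a lattice of rank $3$, in which the coordinates of $S$ span a sublattice of rank
$2$. Fix a non-zero linear form vanishing on this sublattice, non-negative on the
formal variables, and call it the \emph{fiber degree}.

\begin{lm}\label{newton}
{\rm 1.} If $s$ is free, then $\sigma(w,y')$ is the least $u$-degree of a
$w$-leading term.

{\rm 2.} Suppose that $s$ is a crossing. Let $\xi$ be a primitive monomial of
weight $0$ and fiber degree $0$. The $w$-leading terms of least fiber degree
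differ by powers of $\xi$. If the two extreme ones differ by $\xi^l$ with
$l\geqq0$, then $\sigma(w,y')\leqq l+1$.
\end{lm}

\begin{proof}
By Lemma \ref{red}, the part of $\omega({\rm in}_w(a))$ of least $u$-degree in 1,
or of least fiber degree in 2, is non-zero and comes from the corresponding
terms. This proves 1. In 2, this part is a monomial times a polynomial of degree
at most $l$ in $\xi$, whose coefficients are constant logarithmic forms. The fiber
is $\{\xi=\lambda\}$ for some $\lambda\in k^\times$, and allowing a logarithmic
pole along it raises the order by at most $1$.
\end{proof}

\begin{pr}\label{across}
Let $S_0=S$, and let $S_{i+1}\to S_i$ be the blow-up at a point $s_i$, where
$s_{i+1}$ lies above $s_i$. Let $y_i\in Y(S_i)$ be points above $x$ and $s_i$ such
that $y_{i+1}$ lies above $y_i$. Then $\sigma(y_i)\leqq2$ for some $i$.
\end{pr}

\begin{proof}
Suppose that $\sigma(y_i)\geqq3$ for all $i$.

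First assume that the $s_i$ are eventually crossings; we may assume that they all
are. Each pair $(w,y')$ for $y_i$ is then also a pair for $y_0$. The Newton
polyhedron of a reduced representative at $y_0$ has finitely many edges. If
$\sigma(w,y')\geqq3$, one of these edges is parallel to the exponent of $\xi$, by
Lemma \ref{newton}.2, and this determines $E_w$. So only finitely many curves
$E_w$ occur. Each of them has been extracted on $S_i$, or has center different
from $s_i$, for $i\gg0$. This is a contradiction.

Hence infinitely many $s_i$ are free. Let $s,s'$ be two consecutive free ones,
with corresponding points $y,\bar y$. At $y$, write $t=t_1^e$ with $t_1$ a
primitive monomial; then $p\nmid e$. The boundary curve containing $s'$ is given by
a valuation $v$ which is monomial in $(t,u)$. Write $v(u)/v(t_1)=l/m$ in lowest
terms. An interior weight $\bar w$ at $\bar y$ is obtained from an interior weight
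$w$ at $y$ by giving $u$ the positive weight $(l/m)\,w(t_1)$. If
$\sw_{\bar w}(\chi)>0$, then $\sw_w(\chi)>0$. By Lemma \ref{newton}.1, some
$w$-leading term has $u$-degree at most $\sigma(y)$. It follows that \emph{all}
$\bar w$-leading terms have $u$-degree at most $\sigma(y)$.

If $m=1$, we first replace $u$ by $u-\lambda t_1^l$, for the value $\lambda$ of
$u/t_1^l$ at $\bar y$, and take a reduced representative for the new coordinates.
Then $\bar y$ has the same monoid as $y$ and has the formal variable $u/t_1^l$.
Lemma \ref{newton}.1 gives $\sigma(\bar y)\leqq\sigma(y)$. If $m\geqq2$, the fiber
is $u^m/t_1^l=\lambda\neq0$. The argument of Lemma \ref{newton}.2, with
$\xi=u^m/t_1^l$, gives
$$\sigma(\bar y)\leqq\frac{\sigma(y)}m+1<\sigma(y).$$
Here $\sigma(y)$ is finite, since the Newton polyhedron has finitely many
vertices. So the case $m\geqq2$ occurs only finitely often.

From some free point on, the coordinate changes therefore converge to a formal
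coordinate $u$ at a point $y$. The subsequent points above free $s_i$ have monoid
$P$ and formal variable $u/t_1^M$, with $M\to\infty$. Fix a reduced representative
at $y$ for these coordinates.

At most one boundary component through $y$ dominates $S$. If there is one with
positive Swan conductor, let $w_0$ be its weight. Then some $w_0$-leading term
$T_0$ has $u$-degree at most $1$. Otherwise the refined Swan conductor of this
component would vanish along the formal curve $u=0$, which does not lie over
$E_S$; this contradicts condition (b) of \S\ref{ssfib}. If there is no such
component, let $T_0=(0,0)$.

Let $T$ be a term of $u$-degree at least $2$. Along a component dominating $S$,
the order of $T$ is at least that of $T_0$. Along the other components, the orders
of all terms are bounded below, and the substitution $u\mapsto t_1^Mu$ raises the
order of $T$ by at least $M$ more than that of $T_0$. So for $M\gg0$, no such $T$
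is leading for an interior weight. Lemma \ref{newton}.1 now gives
$\sigma(y_i)\leqq1$ for all large $i$ with $s_i$ free, a contradiction.
\end{proof}

\subsection{Existence of clean models}

\begin{thm}\label{main}
Let $k$ be an algebraically closed field of characteristic $p>50000$. Let $X$ be a
variety of dimension $3$ over $k$, let $U\subset X$ be a smooth dense open subset,
and let $\chi\in H^1(U,{\mathbf Q}/\bZ)$. Then there is a proper birational morphism
$X'\to X$, which is an isomorphism over $U$, such that $X'$ is smooth, $X'\sm U$ is
a divisor with simple normal crossings, and $\chi$ is clean at every point of $X'$.
\end{thm}

\begin{proof}
By Nagata compactification and normalization, we may assume that $X$ is proper and
normal. Choose a normal projective model $X_0\subset\bP^r$ dominating $X$. Choose
also an open subset $U_0\subset X_0$ which is the complement of an ample divisor,
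which is identified with an open subset of $U$, and on which no homogeneous
coordinate vanishes. Let $(X_1,U_1)$ be given by Proposition \ref{alb} for
$(X_0,U_0)$.

Let $x\in X_1\sm U_1$, and construct $Y(S)$ and $U'$ as in \S\ref{ssfib}. Suppose
that some point $y_0\in Y(S)$ above $x$ is not solvable for $(Y(S),U')$. Blow up its
image in $S$. By Proposition \ref{patch}.2, there is a point $y_1$ above $y_0$ which
is not solvable. Continuing, we obtain a sequence as in Proposition \ref{across},
and $\sigma(y_i)\geqq3$ for all $i$ by Lemma \ref{sig}. This is impossible. So $x$
is solvable for $(X_1,U')$ by Proposition \ref{patch}.2, and then for $(X_1,U_1)$ by
Proposition \ref{undo}.

By Proposition \ref{patch}.1, the pair $(X_1,U_1)$ has a clean modification $Y$. The
ratios of the homogeneous coordinates of $X_0$ are units on $U_1$, so they are
locally monomials times units on $Y$. After a toric modification, $Y$ therefore maps
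to $X_0$ and to $X$. It is then a clean modification of $(X,U_1)$, and Proposition
\ref{undo} gives a clean modification of $(X,U)$.
\end{proof}

\end{document}
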